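\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage,enumitem,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defe}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\nc}{\newcommand}
\nc{\bA}{\mathbb{A}} \nc{\bP}{\mathbb{P}} \nc{\bF}{\mathbb{F}} \nc{\bZ}{\mathbb{Z}}
\nc{\bGm}{\mathbb{G}_m} \nc{\bQl}{\overline{\mathbb{Q}}_\ell} \nc{\kb}{\overline{k}}
\nc{\cI}{\mathcal{I}} \nc{\cP}{\mathcal{P}} \nc{\cO}{\mathcal{O}} \nc{\cK}{\mathcal{K}} \nc{\cL}{\mathcal{L}}
\nc{\hG}{\widehat{G}} \nc{\hT}{\widehat{T}} \nc{\hM}{\widehat{M}} \nc{\hL}{\widehat{L}}
\nc{\fg}{\mathfrak{g}} \nc{\fs}{\mathfrak{s}} \nc{\hfg}{\widehat{\mathfrak{g}}} \nc{\hft}{\widehat{\mathfrak{t}}}
\nc{\hth}{\widehat{\theta}} \nc{\vp}{\varphi} \nc{\crho}{\check{\rho}}
\nc{\Ai}{\mathrm{Ai}} \nc{\Ad}{\mathrm{Ad}} \nc{\Lie}{\mathrm{Lie}} \nc{\der}{\mathrm{der}}
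\nc{\GL}{\mathrm{GL}} \nc{\SL}{\mathrm{SL}} \nc{\PSL}{\mathrm{PSL}} \nc{\Sp}{\mathrm{Sp}} \nc{\SO}{\mathrm{SO}}
\nc{\Res}{\mathrm{Res}} \nc{\val}{\mathrm{val}} \nc{\Sw}{\mathrm{Sw}}

\begin{document}

\title{The Deligne--Simpson problem and monodromy of Airy sheaves for reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $\ell$-adic local systems with values in a simple group and with prescribed wild ramification, in any characteristic $p$ prime to the order of the Weyl group. On a hyperbolic affine curve every collection of local monodromies occurs, up to its unipotent part and without auxiliary ramification. On $\bA^1$ an irreducible isoclinic local monodromy occurs if and only if its slope exceeds one. For $p$ greater than the Coxeter number $h$ we then determine the geometric monodromy group of every Airy sheaf of Jakob, Kamgarpour and Yi. Their conjecture on this group holds when $p\neq 2h+1$. When $p=2h+1$ the principal Airy sheaves have finite monodromy $\PSL_2(p)$; for $E_8$ this is $\PSL_2(61)$.
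\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $f$ be a polynomial of degree $n+1$ over a finite field of characteristic $p>n+1$. The exponential sums
\[
z\longmapsto -\sum_x\psi(f(x)+zx)
\]
are the Frobenius traces of Katz's Airy sheaf, a local system of rank $n$ on $\bA^1$ with slope $1+1/n$ at $\infty$. For $p>2n+1$ its geometric monodromy group is $\SL_n$ or $\Sp_n$, up to scalars \cite{Katz87}. Let $\hG$ be an almost simple group over $\bQl$ with Weyl group $W$ and Coxeter number $h$. This article concerns two questions suggested by Katz's example. Which local monodromies do $\hG$-local systems have, and what are the global monodromy groups of those on $\bA^1$?

\subsubsection{Prescribing local monodromy}
The first question is the Deligne--Simpson problem. For complex $\hG$-connections with an isoclinic singularity it is treated in \cite{JY, KW}. In characteristic $p$, the Katz--Gabber theorem \cite{Katz86} extends any local monodromy at $\infty$ to $\bGm$, but it introduces tame ramification at $0$ which cannot be chosen. Examples with controlled ramification at every point have been built one family at a time from rigid automorphic data. They include the Kloosterman sheaves of \cite{HNY, Yun} and the Airy sheaves of \cite{JKY}.

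\subsubsection{Airy sheaves}
For $p>h$, Jakob, Kamgarpour and Yi \cite{JKY} attach a $\hG$-local system $\Ai_\chi$ on $\bA^1$ to certain characters $\chi$ of the pro-$p$ part $S(1)$ of a Coxeter torus $S$. They conjecture that its monodromy group is the differential Galois group of the Airy $\hG$-connection, which was computed by Kamgarpour and Sage \cite{KS}. Xu and Yi \cite{XY} determined the local structure of Airy sheaves and proved their rigidity. They also confirmed the conjecture for the sheaf corresponding to the connection $d-(N^-+zE_\theta)dz$ when $p>2n+1$, where $n$ is the least dimension of a non-trivial representation of $\Lie(\hG)$. For $E_8$ this means $p>497$.

\subsection{Overview of our main results}
Let $\cI\supset\cP$ be the inertia and wild inertia groups at a point of a curve over $\overline{\bF}_p$. The \emph{slope} of a homomorphism $\cI\to\hG$ is the largest break of $\hfg=\Lie(\hG)$.

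\begin{defe}
An \emph{inertial parameter} is a continuous homomorphism $\vp:\cI\to\hG$ with finite image. It is \emph{irreducible} if its centralizer is finite. An irreducible parameter is \emph{isoclinic} if all non-zero breaks of $\hfg$ are equal.
\end{defe}

We call a local system \emph{arithmetic} if it is defined over a finite field. By Grothendieck's theorem its local monodromy at a point has the form $\vp\cdot\exp(t_\ell N)$, where $\vp$ is an inertial parameter and $N\in\hfg^\vp$ is nilpotent. We call $\vp$ the \emph{finite part}. It is the whole local monodromy when $\hfg^\vp$ is abelian, in particular when $\vp$ is irreducible.

\begin{thm}\label{t:existence}
Assume $p\nmid |W|$. Let $X$ be a smooth connected projective curve over $\overline{\bF}_p$, let $\Sigma\subset X$ be finite and non-empty, and let $\vp_x$ be an inertial parameter at each $x\in\Sigma$. Suppose that one of the following holds:
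\begin{enumerate}[label=(\roman*)]
\item $X\setminus\Sigma$ is neither $\bA^1$ nor $\bGm$;
\item $X\setminus\Sigma=\bGm$, and one of the two parameters is irreducible;
\item $X\setminus\Sigma=\bA^1$, and $\vp_\infty$ is irreducible and isoclinic of slope $\nu>1$.
\end{enumerate}
Then there is a semisimple arithmetic $\hG$-local system on $X\setminus\Sigma$ whose local monodromy at each $x\in\Sigma$ has finite part $\vp_x$. In (iii) the condition $\nu>1$ is also necessary.
\end{thm}

The local monodromy of an Airy sheaf is the case $\nu=1+1/h$ of (iii).

We turn to monodromy groups, which are always understood to be geometric. Since the centre of $\hG$ has order prime to $p$, local systems on $\bA^1$ lift uniquely through isogenies. We therefore take $\hG$ adjoint. Its proper connected reductive subgroups with Coxeter number $h$ are the following \cite[Theorem 3]{KS}. All of them are adjoint, and $D_4$ contains three conjugacy classes of type $B_3$.
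\begin{equation}\label{eq:table}
\begin{array}{c|c|c}
\hG & H & \text{exponents of $\hG$ lost in $H$}\\ \hline
A_{2n-1},\ n\ge2 & C_n & 2,4,\dots,2n-2\\
D_{n+1},\ n\ge 3 & B_n & n\\
E_6 & F_4 & 4,8\\
B_3 & G_2 & 3\\
D_4 & G_2 & 3,3
\end{array}
\end{equation}

\begin{thm}\label{t:monodromy}
Assume $p>h$ and $\hG$ adjoint. Consider a $\hG$-local system on $\bA^1$ of slope $d/h$ with $\gcd(d,h)=1$, and let $H$ be its monodromy group. Then one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item $H$ is $\hG$ or one of the subgroups in \eqref{eq:table};
\item $p=2h+1$ and $H\cong\PSL_2(p)$;
\item $p=h+1$, $p\nmid d$, and $H$ is finite.
\end{enumerate}
\end{thm}

For Airy sheaves we determine which case occurs. Each $H$ in \eqref{eq:table} defines a subtorus $S_H\subset S$ whose Lie algebra lives in the degrees given by the last column, see \S\ref{ss:folding}. Put $S_{\hG}=1$. We call $\chi$ \emph{principal} if it has no terms in degrees $2,\dots,h-1$, see \S\ref{ss:datum}. For $\GL_n$ this corresponds to $f=ax^{n+1}+bx$.

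\begin{thm}\label{t:airy}
Assume $p>h$ and $\hG$ adjoint.
\begin{enumerate}[label=(\roman*)]
\item If $p=2h+1$ and $\chi$ is principal, the monodromy group of $\Ai_\chi$ is $\PSL_2(p)$.
\item In all other cases it is connected. Its type is that of the smallest $H$, among $\hG$ and the subgroups in \eqref{eq:table}, such that $\chi$ is trivial on $S_H\cap S(1)$.
\end{enumerate}
\end{thm}

A principal character is trivial on every $S_H\cap S(1)$, and then (ii) gives the differential Galois group of $d-(N^-+zE_\theta)dz$. Thus the conjecture of \cite{JKY} holds for $p\ne 2h+1$ and fails for $p=2h+1$. For example, for $p\ge31$ every $E_8$-Airy sheaf has monodromy $E_8$, except for the principal ones in characteristic $61$.

\begin{rem}
For Katz's Airy sheaves the exception at $p=2h+1$ goes back to Kubert, see \cite{Katz18}. Starting from the known embeddings $\PSL_2(2h+1)\subset\hG$, Gross \cite{Gross} used a Deligne--Lusztig cover of $\bGm$ to produce rigid local systems with finite monodromy. We use his cover in the opposite direction, to show that a given Hecke eigenvalue has finite monodromy. The embedding is then a consequence, see Remark \ref{r:kostant}.
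\end{rem}

\subsection{Outline of our approach}
Section \ref{s:local} describes inertial parameters in terms of maximal tori. In Section \ref{s:types} we attach to each parameter a representation of a compact open subgroup which detects it. This step rests on the recent preprints of Cotner and Feng \cite{CF}, which compute the Fargues--Scholze parameters of Yu's supercuspidal representations on inertia. Theorems \ref{t:existence} and \ref{t:airy} both depend on that work.

In Section \ref{s:existence} we prove Theorem \ref{t:existence} by constructing an automorphic function supported on one double coset and applying the theorem of V.~Lafforgue. Globalization by such Poincar\'e series is classical, cf.\ \cite{GanLomeli}. Here it has to be done without auxiliary ramification. On $\bA^1$ we find the double coset using the Kostant section, as in the study of generic supercuspidal representations in \cite{DR}.

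Section \ref{s:monodromy} proves Theorem \ref{t:monodromy}. For infinite groups we follow \cite{KS, XY} in using the Coxeter element, but we obtain connectedness without a bound on the dimension of a representation. For finite groups we use results that rely on the classification of finite simple groups. Section \ref{s:airy} proves Theorem \ref{t:airy}.

\subsection{Open problems}
\subsubsection{Unipotent monodromy}
Theorem \ref{t:existence} does not control the operator $N$ when $\hfg^{\vp_x}$ is not abelian. It is therefore not a complete solution of the Deligne--Simpson problem.

\subsubsection{Several breaks}
We expect that every irreducible parameter whose non-zero adjoint breaks all exceed one occurs on $\bA^1$. Our proof covers only the isoclinic ones.

\section{Inertial parameters}\label{s:local}

\subsection{Notation and setup}
Let $k$ be a finite field of characteristic $p\neq\ell$ and $\psi$ a non-trivial additive character. We always assume $p\nmid|W|$, which holds if $p>h$. Let $G$ be the split group over $k$ dual to $\hG$, of rank $r$, with Borel subgroup $B=TU$. We fix root vectors $E_\alpha$ and a non-degenerate invariant form $\kappa$ on $\fg=\Lie(G)$. We write $N^-$ for the sum of the $E_{-\alpha}$ over the simple roots, $E_\theta$ for the highest root vector, and $\crho$ for the half sum of positive coroots.

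Let $F=k(\!(t)\!)$, $\cO=k[\![t]\!]$ and $z=t^{-1}$. The groups $\cI\supset\cP$ of $F$ do not change when $k$ is enlarged, and we enlarge $k$ freely. We fix a topological generator $\tau$ of a complement to $\cP$ in $\cI$. On $\fg(F)$ we use the pairing $\langle X,Y\rangle=\Res\,\kappa(X,Y)\frac{dt}{t}$. Moy--Prasad filtrations are denoted $G_{x,a}$, $\fg_{x,a}$ and $S_a$, with $\val(t)=1$.

We need two standard facts about groups over $\bQl$.
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} In a connected reductive group whose Weyl group has order prime to $p$, every finite $p$-subgroup lies in a maximal torus and its centralizer is a Levi subgroup \cite{SS, Steinberg}.
\item\label{G2} If $w\in W$ has an eigenvalue of order $h$, then $w$ is a Coxeter element, the eigenvalue is simple, and the eigenvector is regular. In the adjoint group every lift of $w$ has order $h$ and its fixed subalgebra is a Cartan subalgebra. No element of smaller order has an abelian fixed subalgebra \cite{Kostant, Springer}.
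\end{enumerate}

\subsection{The torus of a parameter}
Let $\vp$ be an inertial parameter. Choose a maximal torus of its centralizer and let $\hM$ be the centralizer of that torus. Then $\hM$ is a Levi subgroup containing $\vp(\cI)$, and $Z_{\hM}(\vp)^\circ=Z(\hM)^\circ$. If $\vp$ is irreducible, then $\hM=\hG$.

\begin{lem}\label{l:torus}
\begin{enumerate}
\item The centralizer of $\vp(\cP)$ in $\hM$ is a maximal torus $\hT\supset\vp(\cP)$. The image $w$ of $\vp(\tau)$ in the Weyl group of $\hM$ is elliptic.
\item A continuous homomorphism $\vp':\cI\to\hM$ which agrees with $\vp$ on $\cP$, and agrees with $\vp$ modulo $\hM^\der$, is conjugate to $\vp$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \ref{G1} the centralizer is a Levi subgroup $\hL\supset\vp(\cP)$. The fixed space of $\vp(\tau)$ in $\Lie(\hL)$ is the centre of $\Lie(\hM)$. An automorphism of a non-zero semisimple Lie algebra has a non-zero fixed vector, so $\hL$ is a torus. The description of the fixed space now says that $w$ is elliptic.

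(2) The element $\vp'(\tau)\vp(\tau)^{-1}$ centralizes $\vp(\cP)$, so it lies in the torus $\hT\cap\hM^\der$. As $w$ is elliptic, it equals $c\,w(c)^{-1}$ for some $c\in\hT$. Then $\vp'=\Ad_c\circ\vp$.
\end{proof}

\subsection{Slopes with denominator $h$}
In this subsection $\hG$ is adjoint.

\begin{defe}
A \emph{Coxeter pair} $(A,n)$ consists of a non-trivial finite elementary abelian $p$-subgroup $A\subset\hG$ and an element $n$ normalizing $A$, such that all eigenvalues of $n$ on $A\otimes\overline{\bF}_p$ have order $h$.
\end{defe}

\begin{lem}\label{l:coxeter}
\begin{enumerate}
\item Let $(A,n)$ be a Coxeter pair. The centralizer of $A$ is a maximal torus $\hT$, and $n$ lifts a Coxeter element $w$. The centralizer $\hT^w$ of the pair is killed by $h$.
\item Let $\vp:\cI\to\hG$ be continuous of slope $\nu=d/h$ with $\gcd(d,h)=1$. Let $\cI^\nu$ be the upper ramification group and $\cI_h\subset\cI$ the subgroup of index $h$ containing $\cP$. Then $(\vp(\cI^\nu),\vp(\tau))$ is a Coxeter pair and $\vp(\cI_h)=\vp(\cP)\subset\hT$. Each root defines a character of $\cI_h$ with Swan conductor $d$.
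\end{enumerate}
\end{lem}
\begin{proof}
(1) The centralizer of $A$ is a Levi subgroup $\hL$. Its centre $Z$ is a torus containing $A$, and $n$ acts on $Z$ through an element $w\in W$. This element has an eigenvalue of order $h$ on $Z[p]$. Since its order is prime to $p$, it has such an eigenvalue on $\Lie(Z)$. By \ref{G2}, $w$ is a Coxeter element and $\Lie(Z)$ contains a regular vector. Hence $\hL$ is a torus. The last assertion follows from $1+w+\dots+w^{h-1}=0$.

(2) The characters of $\cI^\nu/\cI^{\nu+}$ form a line over $\kb$, on which $\tau$ acts by a root of unity whose order is the denominator of $\nu$. This gives the Coxeter pair. The group $\vp(\cI)$ normalizes $\vp(\cI^\nu)$, hence $\hT$, and $\vp(\cP)\subset\hT$ because $p\nmid|W|$. Moreover $\vp(\tau)^h=1$ by \ref{G2}. Finally, every root is non-trivial on $\vp(\cI^\nu)$ by (1), so it has break $\nu$ for $\cI$ and break $d$ for $\cI_h$.
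\end{proof}

\section{Types for inertial parameters}\label{s:types}

\subsection{Recollections on the Langlands correspondence}\label{ss:langlands}
Let $M$ be a Levi subgroup of $G$ with connected centre $Z$. We use the following results of V.~Lafforgue, Genestier--Lafforgue, Fargues--Scholze and Li-Huerta \cite{Lafforgue, GL, FS, LH}.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} An irreducible smooth representation $\pi$ of $M(F)$ has a semisimple Langlands parameter. Let $\vp_\pi:\cI\to\hM$ be its restriction to inertia. It is unchanged by unramified twists and compatible with parabolic induction. Its image in $\hM/\hM^\der$ corresponds to the central character of $\pi$ on $Z(\cO)$.
\item\label{L2} Let $\Pi$ be a cuspidal automorphic representation of $M$ over the function field of a curve, with central character of finite order. There is a semisimple arithmetic $\hM$-local system on the unramified locus of $\Pi$ whose Frobenius classes are the Satake parameters. Its local monodromy at any point $x$ has finite part $\vp_{\Pi_x}$.
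\end{enumerate}

\begin{defe}
Let $K\subset G(F)$ be a compact open subgroup. An irreducible smooth representation $\varrho$ of $K$ \emph{detects} $\vp$ if $\vp_\pi$ is conjugate to $\vp$ for every irreducible representation $\pi$ of $G(F)$ containing $\varrho$.
\end{defe}

\subsection{Regular characters}\label{ss:regular}
Let $w$ be an elliptic element of order $m$ in the Weyl group of $M$, and put $E=F(t^{1/m})$. After enlarging $k$, there is a maximal torus $S\subset M_F$, split by the cyclic extension $E$, whose dual is $\hT$ with $\tau$ acting by $w$. A smooth character $\theta$ of $S(F)_{0+}$ determines an $\cI$-equivariant homomorphism $\vp_\theta:\cP\to\hT$ by the rule
\begin{equation}\label{eq:cft}
\lambda\circ\vp_\theta\ \longleftrightarrow\ \theta\circ \mathrm{N}_{E/F}\circ\lambda,\qquad \lambda\in X^*(\hT)=X_*(S).
\end{equation}
The right side is a character of the principal units of $E$, and the arrow is local class field theory. The norm identifies the Galois coinvariants of $S(E)_{0+}$ with $S(F)_{0+}$, because $p\nmid m$. Hence $\theta\mapsto\vp_\theta$ is injective. For the same reason, every equivariant homomorphism $\cP\to\hT$ with finite image is of the form $\vp_\theta$ once $k$ is large enough.

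We call $\theta$ \emph{regular} if no root of $\hM$ is trivial on $\vp_\theta(\cP)$. In that case the construction of Adler and Yu, applied to a Howe factorization of $\theta$, gives a compact open pro-$p$ subgroup $K^+\supset S(F)_{0+}$ of $M(F)$ and a character $\hth$ of $K^+$ extending $\theta$ \cite{Adler, Yu, Fintzen, Kaletha}. Yu's inducing subgroup is $S(F)K'$ for a pro-$p$ group $K'\supset K^+$, and the representation of $K'$ induced from $\hth$ is a multiple of the Heisenberg representation. It follows that the irreducible representations of $M(F)$ containing $\hth$ are the regular supercuspidal representations attached to the extensions of $\theta$ to $S(F)$. Kaletha's parameter for any of them restricts to $\vp_\theta$ on $\cP$. Thus the comparison theorem \cite[Part II, Theorem 10.1.1]{CF} has the following consequence, which is all that we use from it.
\begin{enumerate}[label=(L\arabic*),start=3]
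\item\label{L3} If $\theta$ is regular and the irreducible representation $\pi$ contains $\hth$, then $\vp_\pi|_\cP$ is conjugate to $\vp_\theta$.
\end{enumerate}

\subsection{Types inside an Iwahori subgroup}

\begin{prop}\label{p:types}
After enlarging $k$, every inertial parameter $\vp$ is detected by a representation of an open subgroup of an Iwahori subgroup. If $\vp$ is irreducible and $\vp|_\cP=\vp_\theta$, then it is detected by the character $\hth$ of the pro-$p$ group $K^+$.
\end{prop}
\begin{proof}
Take $\hM$, $\hT$ and $w$ as in Lemma \ref{l:torus}, and write $\vp|_\cP=\vp_\theta$. Then $\theta$ is regular for $M$. If $\vp$ is irreducible, the claim follows from \ref{L3} and Lemma \ref{l:torus}(2).

In general $Z$ is the maximal subtorus of $S$ split over $\kb(\!(t)\!)$, so $S(F)_0=Z(k)\times S(F)_{0+}$. The image of $\vp$ in $\hM/\hM^\der$ defines a character of $Z(\cO)$. We use its restriction to $Z(k)$ to extend $\theta$ to $S(F)_0$, and extend further to $S(F)$. A Howe factorization of $\theta$ relative to $G$ \cite[\S3.6]{Kaletha} gives a twisted Levi sequence $G^0\subset\dots\subset G$. Regularity means that $G^0\cap M=S$, so $S$ is a Levi subgroup of $G^0$.

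To these data Kim and Yu \cite[Theorem 7.5]{KimYu} attach a cover $(K,\varrho)$ of the corresponding type of $M(F)$. Here $K\subset S(F)_0\,G_{y,0+}=Z(\cO)G_{y,0+}$ for a point $y$ in the building of $M$, so $K$ lies in an Iwahori subgroup. Since $\varrho$ is a cover, an irreducible $\pi$ containing it is a subquotient of a representation induced from some $\pi_M$ which contains $\hth$ and on which $Z(\cO)$ acts by $\theta$. By \ref{L1}, \ref{L3} and Lemma \ref{l:torus}(2), $\vp_\pi=\vp_{\pi_M}$ is conjugate to $\vp$.
\end{proof}

\section{Proof of Theorem \ref{t:existence}}\label{s:existence}

Since $\cI$ has cohomological dimension one, each $\vp_x$ lifts to the simply connected cover of $\hG$. We may therefore assume that $G$ is adjoint. Choose $k$ so that $X$ and the points of $\Sigma$ are defined over it. Let $k(X)$ be the function field and $\mathbf{A}$ its ring of ad\`eles.

\begin{lem}\label{l:global}
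Suppose $(K_x,\varrho_x)$ detects $\vp_x$ for each $x\in\Sigma$. View $\varrho=\bigotimes\varrho_x$ as a representation of $\cK=\prod_{x\in\Sigma}K_x\times\prod_{v\notin\Sigma}G(\cO_v)$. Assume that for some $g\in G(\mathbf{A})$ the finite group $\cK\cap g^{-1}G(k(X))g$ fixes a non-zero vector of $\varrho$. Then the conclusion of Theorem \ref{t:existence} holds.
\end{lem}
\begin{proof}
By Frobenius reciprocity, $\varrho$ occurs in the space of functions on $G(k(X))\backslash G(\mathbf{A})$ supported on the image of $g\cK$. These functions are square integrable. By the spectral decomposition \cite{MW}, some irreducible automorphic representation $\Pi$ contains $\varrho$. It is a subquotient of a representation induced from a cuspidal representation of a Levi subgroup \cite{Langlands}. The latter is unramified outside $\Sigma$, and after an unramified twist its central character has finite order. The local system given by \ref{L2} has finite part $\vp_{\Pi_x}$ at $x$ by \ref{L1}, and this is conjugate to $\vp_x$.
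\end{proof}

\subsection{Parts (i) and (ii): trivial stabilizers}
Choose $(K_x,\varrho_x)$ as in Proposition \ref{p:types}. We may conjugate $K_x$ into any Iwahori subgroup. For (i) it thus suffices to find a generically trivial $G$-bundle on $X$, with Borel reductions at the points of $\Sigma$, that has no non-trivial automorphism. Let $B^-$ be the opposite Borel subgroup and $u\in U(k)$ a regular unipotent element. Since $G$ is adjoint, $T\cap uB^-u^{-1}$ is trivial.

If $X=\bP^1$ and $|\Sigma|\ge3$, take the trivial bundle and use $B$, $B^-$ and $uB^-u^{-1}$ at three of the points. If $X$ has positive genus, enlarge $k$ and choose a $T$-bundle $\cL$ of degree zero whose class has trivial stabilizer in $W$. The line bundles $\alpha(\cL)$ are then non-trivial, so the automorphism group of the induced $G$-bundle has identity component $T$. Its component group embeds in the stabilizer of $\cL$ in $W$, so the automorphism group is $T$. Now use $uB^-u^{-1}$ at one point of $\Sigma$.

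For (ii) take the trivial bundle with the reductions $B$ and $B^-$. One of the groups $K_x$ is pro-$p$, so the finite group in Lemma \ref{l:global} is a $p$-subgroup of $T(k)$. Hence it is trivial.

\subsection{Part (iii): the affine line}
We first prove necessity. Suppose that a local system on $\bA^1$ has irreducible isoclinic monodromy of slope $\nu$. By Lemma \ref{l:torus}, $\Sw(\hfg)=(\dim\hfg-r)\nu$. Since $\hfg$ has no $\cI$-coinvariants, $H^2_c(\bA^1,\hfg)=0$. The Grothendieck--Ogg--Shafarevich formula gives $\dim\hfg\le\Sw(\hfg)$, so $\nu>1$.

Conversely let $\nu>1$ and write $\vp_\infty|_\cP=\vp_\theta$. By \eqref{eq:cft}, $\theta$ has depth $\nu$. On $S(F)_{\nu/2+}$ it is given by $\psi\langle X,-\rangle$, for an element $X\in\Lie(S)(F)$ with $\val\,\alpha(X)=-\nu$ for every root $\alpha$. Let $x$ be the point of the building attached to $S$. Then $K^+=S(F)_{0+}G_{x,\nu/2+}$, and on the second factor $\hth$ is $\psi\langle X,-\rangle$ composed with the Moy--Prasad isomorphism. By Proposition \ref{p:types} and Lemma \ref{l:global}, it suffices to choose the embedding of $S$ so that
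\begin{equation}\label{eq:relevant}
\hth\ \text{ is trivial on }\ G(k[z])\cap K^+.
\end{equation}

\subsubsection*{Step 1}
Choose a Kostant section $N^-+\sum_i kY_i$, where $Y_i$ is homogeneous of height $e_i$ and $e_1,\dots,e_r$ are the exponents. Its coordinates are invariant polynomials of degrees $e_i+1$. Stably conjugate regular semisimple elements have canonically isomorphic centralizers, so we may embed $S$ in such a way that
\[
tX=N^-+\sum_i a_iY_i,\qquad \val(a_i)\ge(e_i+1)(1-\nu).
\]
We claim that $x=(\nu-1)\crho$. At this point every term of the sum has valuation at least $1-\nu$. Pass to a tame extension over which the point is hyperspecial, and multiply $tX$ by a scalar of valuation $\nu-1$. The result is integral and its discriminant is a unit, so its reduction is regular semisimple. Thus $S$ extends to a maximal torus of the hyperspecial model. This proves the claim. It also shows that the leading term at $x$ of a non-trivial element of $S(F)_{0+}$ is semisimple and non-zero.

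\subsubsection*{Step 2}
Let $\gamma\in G(k[z])\cap K^+$. We show that $\gamma\in U(k[z])$. In a faithful representation, consider a matrix entry of $\gamma-1$ from weight $\mu$ to weight $\mu'$. As $\gamma\in G_{x,0+}$, its valuation is greater than $(\nu-1)\langle\mu-\mu',\crho\rangle$. A non-zero polynomial in $z$ has valuation at most $0$. Since $\nu>1$, the entry vanishes unless $\langle\mu'-\mu,\crho\rangle>0$. Hence $\gamma\in U$.

\subsubsection*{Step 3}
Write $\gamma=sj$ with $s\in S(F)_{0+}$ and $j\in G_{x,\nu/2+}$. If $s\notin G_{x,\nu/2+}$, then $\gamma$ and $s$ have the same leading term. It is nilpotent by Step 2 and semisimple and non-zero by Step 1, which is impossible. So $\gamma\in U(F)\cap G_{x,\nu/2+}$. Write $\gamma$ as a product of root elements with coordinates $c_\alpha\in k[z]$. Its image under the Moy--Prasad isomorphism is $\sum_{\alpha>0}c_\alpha E_\alpha$, and
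\[
\Big\langle X,\sum_{\alpha>0}c_\alpha E_\alpha\Big\rangle=\sum_{\alpha\text{ simple}}\kappa(E_{-\alpha},E_\alpha)\,\Res\Big(c_\alpha\frac{dt}{t^2}\Big)=0.
\]
This proves \eqref{eq:relevant} and completes the proof of Theorem \ref{t:existence}.

\section{Proof of Theorem \ref{t:monodromy}}\label{s:monodromy}

In this section $p>h$ and $\hG$ is adjoint. Every finite quotient of $\pi_1(\bA^1_{\kb})$ is generated by $p$-elements. By Lemma \ref{l:coxeter}, the monodromy group in Theorem \ref{t:monodromy} is therefore a closed subgroup $H$ with the following property:
\begin{equation}\label{eq:star}
H\text{ contains a Coxeter pair }(A,n),\text{ and }H/H^\circ\text{ is generated by $p$-elements.}
\end{equation}

\subsection{Infinite subgroups}

\begin{prop}\label{p:infinite}
An infinite closed subgroup satisfying \eqref{eq:star} is $\hG$ or one of the subgroups in \eqref{eq:table}.
\end{prop}
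\begin{proof}
A finite subgroup of a parabolic subgroup lies in a Levi factor. The finite group $\langle A,n\rangle$ has finite centralizer, so it lies in no proper parabolic subgroup. By the Borel--Tits theorem $H^\circ$ is reductive.

Since $r\le h-1\le p-2$, the group $\GL_r(\bZ)$ has no element of order $p$. Hence the Weyl group of $H^\circ$ has order prime to $p$, and $H/H^\circ$ acts trivially on the based root datum of $H^\circ$. Thus $H=H^\circ C$, where $C$ is the centralizer of $H^\circ$ in $H$. The connected centre of $H^\circ$ is central in $H$ and therefore trivial. So $H^\circ$ is semisimple and $C$ is finite.

The fixed space of $A$ in $\Lie(H)$ is the abelian algebra $\hft\cap\Lie(H)$. By \ref{G1}, the image $\overline{A}$ of $A$ in the adjoint group $H/C$ has as its centralizer a maximal torus $\overline{T}\supset\overline{A}$. In particular $\overline{A}\neq1$. So $n$ has an eigenvalue of order $h$ on $\overline{T}[p]$, and hence on $\Lie(\overline{T})=\hft\cap\Lie(H)$. Choose an eigenvector in the Lie algebra of a single simple factor $H_1$ of $H^\circ$. It is regular in $\hfg$ by \ref{G2}, so the centralizer of $H_1$ lies in $\hT$. It follows that $H^\circ=H_1$ and that $C$ is abelian. Then $C$ is central in $H$, so $C\subset\hT^w$ has order prime to $p$. Therefore $H=H^\circ$.

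The Weyl group of $H$ contains an element with an eigenvalue of order $h$. So $h$ divides one of its degrees, and the Coxeter number of $H$ is at least $h$. It is at most $h$ by \ref{G2}, because $n^h=1$ and the fixed subalgebra of $n$ is abelian. We conclude by \cite[Theorem 3]{KS}.
\end{proof}

\subsection{Finite subgroups}

\begin{lem}\label{l:exponent}
A finite subgroup $\Gamma$ satisfying \eqref{eq:star} has no non-trivial normal $p$-subgroup and no element of order $p^2$.
\end{lem}
\begin{proof}
The centralizer of a non-trivial normal $p$-subgroup is a proper Levi subgroup $\hL$ normalized by $\Gamma$. As $N(\hL)/\hL$ has order prime to $p$, we would get $\Gamma\subset\hL$. This is impossible because $\Gamma$ has finite centralizer.

The group $\Gamma$ is conjugate to a subgroup of $\hG(\overline{\mathbb{Q}})$, and it has good reduction over a finite extension of $\mathbb{Q}_p$ \cite[Proposition 8]{Serre}. The kernel of the reduction map $\Gamma\to\hG(\overline{\bF}_p)$ is a normal $p$-subgroup, so the map is injective. For $p\ge h$, non-trivial unipotent elements of $\hG(\overline{\bF}_p)$ have order $p$ \cite{Testerman}.
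\end{proof}

For the classical types we need the following theorems. In all of them $\Delta$ is a finite irreducible complex linear group of degree $\delta$ whose Sylow $p$-subgroup $Q$ is not normal.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} One has $\delta\ge(p-1)/2$ \cite{FT}. If $\delta<p-1$, then a subgroup of index $p$ in $Q$ is normal in $\Delta$ \cite{Feit}.
\item\label{F2} Suppose $\Delta$ is primitive with centre of order prime to $p$, $\delta=p-1$, $p>7$ and $|Q|>p$. Then $Q$ is a trivial intersection subgroup \cite{Lindsey}.
\item\label{F3} If $Q$ is a trivial intersection subgroup, then $\delta>|Q|^{1/2}-1$ \cite{BLM}.
\item\label{F4} Suppose $|Q|=p$. If $\delta=(p-1)/2$, or if $p>7$ and $\delta<(2p+1)/3$, then $\Delta/Z(\Delta)\cong\PSL_2(p)$ \cite{Brauer, Tuan}.
\end{enumerate}

\begin{prop}\label{p:finite}
Let $p>h+1$ and let $\Gamma$ be a finite subgroup satisfying \eqref{eq:star}. Then $p=2h+1$ and $\Gamma\cong\PSL_2(p)$.
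\end{prop}
\begin{proof}
Let $H\supset\Gamma$ be a closed subgroup of least positive dimension. By Proposition \ref{p:infinite}, $H^\circ\Gamma$ is a connected adjoint simple group with Coxeter number $h$. We replace $\hG$ by this group. Then $\Gamma$ is Lie primitive, that is, it lies in no proper closed subgroup of positive dimension.

\emph{Exceptional types.} By Borovik's theorem \cite{Borovik}, there are three possibilities. The group $\Gamma$ is almost simple, or it has socle $\mathrm{Alt}_5\times\mathrm{Alt}_6$ in $E_8$, or it lies in one of
\[
2^3.\SL_3(2)\subset G_2,\quad 3^3.\SL_3(3)\subset F_4,\quad 3^{3+3}.\SL_3(3)\subset E_6,\quad 5^3.\SL_3(5),\ 2^{5+10}.\SL_5(2)\subset E_8.
\]
In the last two cases all prime divisors of $|\Gamma|$ are at most $h+1$. So $\Gamma$ is almost simple. The possible socles are listed in \cite{LS}, see also \cite[Chapter 1]{Litterick}. Their outer automorphism groups involve only the primes $2,3,5$, so $\Gamma$ is simple. The groups on the list whose order has a prime divisor $p>h+1$ are the groups $\PSL_2(p)$ with $p$ as follows:
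\[
\begin{array}{c|ccccc}
\hG & G_2&F_4&E_6&E_7&E_8\\ \hline
h&6&12&12&18&30\\
p&13&17&17,\,19&29,\,37&41,\,61
\end{array}
\]
The element $n$ induces an automorphism of order $h$ of the Sylow subgroup $A$, so $h$ divides $(p-1)/2$. This leaves only $p=2h+1$.

\emph{Classical types.} Let $\Delta$ be the preimage of $\Gamma$ in $\SL_h$, $\Sp_h$, $\SO_{h+1}$ or $\SO_{h+2}$, and let $\delta$ be the degree. In the orthogonal cases $h$ is even and we may assume $h\ge6$. The group $\Delta$ is irreducible because $\Gamma$ is Lie primitive. We have $\delta\le p-1$, with equality only for $\SO_{h+2}$ and $p=h+3$. The group $\Delta$ is primitive, because $\Gamma$ acts trivially on any set with fewer than $p$ elements. By Lemma \ref{l:exponent} it has no non-trivial normal $p$-subgroup.

If $\delta<p-1$, then $|Q|=p$ by \ref{F1}. If $\delta=p-1$ and $|Q|\ge p^2$, then \ref{F2} and \ref{F3} give $\delta>p-1$, a contradiction. So $|A|=p$ in all cases, and $h$ divides $p-1$. Write $p-1=mh$, where $m\ge2$. By \ref{F1}, $mh/2\le\delta$, and $\delta<3h/2$ in each of the four cases. Thus $m=2$. Finally, $\delta=(p-1)/2$ in the first two cases, while $p\ge13$ and $\delta\le h+2<(2p+1)/3$ in the orthogonal cases. Hence $\Gamma\cong\PSL_2(p)$ by \ref{F4}.
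\end{proof}

\subsection{End of the proof}
By Propositions \ref{p:infinite} and \ref{p:finite}, it remains to show that $p\nmid d$ when the monodromy group is finite. By Lemmas \ref{l:coxeter}(2) and \ref{l:exponent}, each root then defines a character of $\cI_h$ of order $p$ and Swan conductor $d$. By Artin--Schreier theory such a conductor is prime to $p$.

\section{The monodromy of Airy sheaves}\label{s:airy}

In this section $G$ is simply connected. Except in \S\ref{ss:cover}, we assume $p>h$.

\subsection{The Airy datum and its local monodromy}\label{ss:datum}
We recall the construction of \cite{JKY}. It is compatible with extension of $k$, so we may assume that $k$ contains the roots of unity used below. Put $I(j)=G_{x,j/h}$ for $x=\crho/h$, and give $t^aE_\alpha$ the degree $ah+\langle\alpha,\crho\rangle$. The element
\[
\tilde X=t^{-1}N^-+t^{-2}E_\theta
\]
is regular semisimple of degree $-(h+1)$. Its centralizer is the Coxeter torus $S$. Put $S(j)=S(F)\cap I(j)$, and let $\fs_j$ be the part of degree $j$ of its Lie algebra. This part is non-zero exactly when $j$ is congruent to an exponent modulo $h$.

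For $h$ even the level group is $J=S(1)I(1+h/2)$, and $\chi$ is any character of $J$ extending the character $\psi\langle\tilde X,-\rangle$ of $I(1+h/2)$. For $h$ odd, the second factor is replaced by a group between $I(\frac{h+3}{2})$ and $I(\frac{h+1}{2})$, obtained from the former by adding affine root subgroups. In both cases there is a unique simple $(J,\chi)$-equivariant perverse sheaf on the stack of $G$-bundles on $\bP^1$ with level $I(h+2)$ at $\infty$. It is a Hecke eigensheaf. Its eigenvalue $\Ai_\chi$ is defined over $k$ and is semisimple in every representation.

Since $2p>h+1$, the truncated exponential identifies $\bigoplus_{j=2}^{h+1}\fs_j$ with $S(2)/S(h+2)$. We say that $\chi$ is \emph{principal} if it is trivial on $\fs_j$ for $2\le j\le h-1$. For $p>h+1$ the identification extends to $S(1)/S(h+2)$.

The restriction of $\chi$ to $S(1)$ is regular in the sense of \S\ref{ss:regular}. We write $\vp_\chi$ for the corresponding homomorphism $\cP\to\hT$.

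\begin{lem}\label{l:compare}
The slope of $\Ai_\chi$ is $1+1/h$. There is a $\hG$-local system $\sigma$ on $\bA^1$ with the same slope and with isomorphic monodromy group, such that $\sigma|_\cP=\vp_\chi$.
\end{lem}
\begin{proof}
The trace function of the eigensheaf is a non-zero Hecke eigenfunction. Under $K^+\subset J$ it transforms by $\hth$, where $\theta=\chi|_{S(1)}$. It therefore generates a supercuspidal representation of $G(F)$, so it is a cusp form. Choose an irreducible summand of the automorphic representation that it generates, and let $\sigma$ be given by \ref{L2}. By \ref{L3} we may assume $\sigma|_\cP=\vp_\chi$, so $\sigma$ has slope $1+1/h$. The local systems $\Ad\circ\sigma$ and $\Ad\circ\Ai_\chi$ have the same Frobenius traces. Both are geometrically semisimple, so they are geometrically isomorphic. As $\Ad$ is faithful, the lemma follows.
\end{proof}

\subsection{Connected monodromy}\label{ss:folding}
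For each of the first four rows of \eqref{eq:table}, the subgroup $H$ fixes a vector in a minuscule representation $V$ of the simply connected cover of $\hG$. Let $\Omega$ be the set of weights of $V$ whose orbit under the Coxeter element $w$ has fewer than $h$ elements. The data are as follows.
\[
\begin{array}{c|c|c|c|c}
\hG\supset H & V & \dim V & h & |\Omega|\\ \hline
A_{2n-1}\supset C_n & \wedge^2 & n(2n-1) & 2n & n\\
D_{n+1}\supset B_n & \text{vector} & 2n+2 & 2n & 2\\
E_6\supset F_4 & \text{minuscule} & 27 & 12 & 3\\
B_3\supset G_2 & \text{spin} & 8 & 6 & 2
\end{array}
\]
The three classes of $B_3\subset D_4$ correspond to the three representations of dimension $8$. In each row $|\Omega|$ is the dimension of the zero weight space of $V|_H$, and
\begin{equation}\label{eq:omega}
(h+1)|\Omega|-\dim V=h.
\end{equation}

Let $S_H\subset S$ be the subtorus whose rational cocharacter space is spanned by $\Omega$. The eigenvalues of $w$ on this space correspond to the exponents in \eqref{eq:table}. For $G_2\subset D_4$, let $S_H$ be generated by the three subtori attached to $B_3$. By \eqref{eq:cft}, $\chi$ is trivial on $S_H\cap S(1)$ if and only if the weights in $\Omega$ are trivial on $\vp_\chi(\cP)$. Here we lift this $p$-group uniquely to the simply connected cover.

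\begin{prop}\label{p:folding}
Let $\sigma$ be a $\hG$-local system on $\bA^1$ of slope $1+1/h$ with infinite monodromy group, and let $H$ be as in the table above. The monodromy group lies in a conjugate of $H$ if and only if the weights in $\Omega$ are trivial on $\sigma(\cP)$.
\end{prop}
\begin{proof}
Let $(A,n)$ be the Coxeter pair of $\sigma$. Suppose that $\sigma$ takes values in $H$. By \ref{G1}, the centralizer $\hT\cap H$ of $A$ in $H$ is a maximal torus of $H$. It contains $\sigma(\cP)$ and is normalized by $n$. The weights of $V$ vanishing on its Lie algebra form a $w$-stable set with $|\Omega|<h$ elements. This set must be $\Omega$.

Conversely, suppose that $\Omega$ is trivial on $\sigma(\cP)$, and lift $\sigma$ to the simply connected cover. All breaks of $V$ are at most $1+1/h$, and at least $|\Omega|$ of them vanish. By \eqref{eq:omega}, the compactly supported Euler characteristic of $V$ on $\bA^1$ is
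\[
\dim V-\Sw(V)\ \ge\ \dim V-\frac{h+1}{h}\big(\dim V-|\Omega|\big)=1.
\]
Hence $H^2_c(\bA^1,V)\ne0$. By Proposition \ref{p:infinite} the monodromy group is $\hG$ or appears in \eqref{eq:table}. It is thus reductive and fixes a vector in $V$. Among those groups, only the ones contained in a conjugate of $H$ do so.
\end{proof}

\subsection{A cover of genus zero}\label{ss:cover}
Here we assume only that $p\nmid|W|$.

\begin{prop}\label{p:cover}
Suppose $q=2h+1$ is a power of $p$. Let $\sigma$ be a $\hG$-local system on $\bGm$ whose slope at $\infty$ is $1/h$ and whose local monodromy at $0$ has order dividing $h+1$. Then its monodromy group is $\PSL_2(q)$.
\end{prop}
\begin{proof}
We work over $\kb$. Let $s$ be the coordinate on $\bGm$ and $v=s^{1/h}$. By Lemma \ref{l:coxeter}(2), each $\lambda\in X^*(\hT)$ gives a character of $\cI_h$ of $p$-power order and Swan conductor at most one. This is the Artin--Schreier character of $a(\lambda)v$ for a unique $a(\lambda)\in\kb$. The map $a$ is additive and non-zero, and $a(w\lambda)=\zeta a(\lambda)$ for some $\zeta$ of order $h$. Its image is therefore a vector space over $\bF_p(\zeta)=\bF_q$. It has dimension one, because $\zeta$ is a simple eigenvalue of $w$. After rescaling $s$ we may assume that the image is $\bF_q$. The extension of $\kb(\!(1/s)\!)$ cut out by $\sigma$ is then
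\begin{equation}\label{eq:local}
v^h=s,\qquad y^q-y=v.
\end{equation}

Now consider the quotient map $\pi:\bP^1\to\bP^1/\PSL_2(q)\cong\bP^1$, with coordinate $y$ on the source. It is ramified along two orbits. The first is $\bP^1(\bF_q)$, with stabilizers of order $qh$. The second is $\bP^1(\bF_{q^2})\setminus\bP^1(\bF_q)$, with cyclic stabilizers of order $h+1$. Choose the coordinate $s$ on the target so that they lie over $\infty$ and $0$ respectively.

The function $(y^q-y)^h$ is invariant under the stabilizer of $y=\infty$ and has a pole of order $qh$ there. After rescaling, $s-(y^q-y)^h$ is thus regular at $y=\infty$. Hence $y^q-y$ differs from an $h$-th root of $s$ by an element of positive valuation. By Hensel's lemma, the local extension of $\pi$ at $\infty$ is \eqref{eq:local}.

It follows that $\pi^*\sigma$ is unramified on all of $\bP^1$, so it is trivial. Therefore $\sigma$ factors through $\PSL_2(q)$. This group is simple and $\sigma$ is non-trivial.
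\end{proof}

\begin{rem}\label{r:kostant}
The Galois group $\bF_q\rtimes\mu_h$ of \eqref{eq:local} embeds in $\hT[p]\rtimes\langle n\rangle$, where $n$ lifts a Coxeter element. This gives an irreducible parameter of slope $1/h$. The group $\hG$ also contains a regular semisimple element of order $h+1$. Theorem \ref{t:existence}(ii) and Proposition \ref{p:cover} then show that $\PSL_2(2h+1)$ embeds in $\hG$ whenever $2h+1$ is a power of a prime not dividing $|W|$. The embedding was conjectured by Kostant and is known case by case. Serre \cite{Serre} gave a uniform proof when $2h+1$ is prime. The present argument also covers $\PSL_2(25)\subset F_4$.
\end{rem}

\subsection{Symmetries of principal Airy sheaves}

\begin{prop}\label{p:descent}
Let $p>h+1$ and let $\chi$ be principal. After a translation of $\bA^1$, the restriction of $\Ai_\chi$ to $\bGm$ is the pull-back under $z\mapsto z^{h+1}$ of a $\hG$-local system on $\bGm$. The latter has slope $1/h$ at $\infty$ and local monodromy of order dividing $h+1$ at $0$.
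\end{prop}
\begin{proof}
An automorphism $g$ of $\bA^1$, combined with conjugation by an element of the adjoint torus, acts on $G(F)$ and preserves $G(k[z])$ and each $I(j)$. It therefore acts on the moduli stack and on the Hecke correspondences. Suppose it preserves $J$ and carries $\chi$ to another Airy character $\chi'$. By uniqueness it carries the one eigensheaf to the other. Hence $g$ identifies $\Ai_\chi$ and $\Ai_{\chi'}$ as $\hG$-local systems.

\emph{Translations.} The map $g_c:z\mapsto z+c$ sends $t$ to $t-ct^2+\cdots$. Checking on root subgroups and on the torus, we find $g_c(\gamma)\gamma^{-1}\in I(j+h)$ for $\gamma\in I(j)$ and $j\ge1$. So $g_c$ preserves $J$, and $\chi\circ g_c$ agrees with $\chi$ on $J\cap I(2)$. The induced map $I(1)/I(2)\to I(h+1)/I(h+2)$ kills the simple root vectors and sends $tE_{-\theta}$ to $-ct^2E_{-\theta}$. A generator of the line $\fs_1$ is semisimple, so its coefficient of $tE_{-\theta}$ is non-zero. Also $\langle\tilde X,t^2E_{-\theta}\rangle\neq0$. We can therefore choose $c$ so that $\chi\circ g_c$ is trivial on $\fs_1$, and we replace $\chi$ by this character.

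\emph{Rotations.} For $\eta\in\mu_{h+1}$, combine $t\mapsto\eta^ht$ with conjugation by $\crho(\eta)$. This automorphism acts in degree $j$ by $\eta^j$. It fixes $\tilde X$ and preserves $J$. It also fixes $\chi$, which is now trivial on $\fs_j$ for all $j\le h$. Hence the isomorphism class of $\Ai_\chi$ is invariant under $\mu_{h+1}$.

\emph{Descent.} The pairs consisting of a rotation $\eta\in\mu_{h+1}$ and an isomorphism $\eta^*\Ai_\chi\cong\Ai_\chi$ form an extension of $\mu_{h+1}$ by $\mathrm{Aut}(\Ai_\chi)$. By Lemma \ref{l:coxeter}, $\mathrm{Aut}(\Ai_\chi)\subset\hT^w$ is killed by $h$, so the extension splits. Thus $\Ai_\chi$ descends to $[\bA^1/\mu_{h+1}]$. This gives the required local system on $\bGm$. Its slope is $(1+1/h)/(h+1)=1/h$.
\end{proof}

\subsection{Proof of Theorem \ref{t:airy}}
Suppose $p=2h+1$ and $\chi$ is principal. By Propositions \ref{p:descent} and \ref{p:cover}, the monodromy group of $\Ai_\chi$ is a normal subgroup of $\PSL_2(p)$ with cyclic quotient. So it is $\PSL_2(p)$, which proves (i).

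For (ii) we work with the local system $\sigma$ of Lemma \ref{l:compare}. Suppose its monodromy group is finite, and apply Theorem \ref{t:monodromy} with $d=h+1$. Case (iii) of that theorem cannot occur, since there $p=d$. Hence $p=2h+1$ and $\vp_\chi(\cP)$ has order $p$. Then $w$ acts on $\vp_\chi(\cP)$ by a scalar. By \eqref{eq:cft}, $\chi$ is an eigenvector for $w$ acting on the characters of
\[
S(1)/S(h+2)=\bigoplus_{j=1}^{h+1}\fs_j.
\]
The action on $\fs_j$ is by $\zeta^j$, where $\zeta$ has order $h$ and so lies in $\bF_p$. As $\chi$ is non-trivial on $\fs_{h+1}$, it is trivial on $\fs_j$ for $j\not\equiv1\pmod h$. Thus $\chi$ is principal and we are in case (i).

In all other cases the monodromy group is infinite. By Proposition \ref{p:infinite} it is $\hG$ or one of the subgroups in \eqref{eq:table}, and Proposition \ref{p:folding} identifies it. In type $D_4$ it is $G_2$ precisely when it lies in a subgroup $B_3$ from each of the three classes. This proves (ii). \qed

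\end{document}
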